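\documentclass[12pt,oneside]{amsart}
\usepackage{amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[A Nakai--Moishezon criterion]{A transcendental Nakai--Moishezon criterion on compact complex manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact complex manifold, not assumed to be K\"ahler. We prove that a semipositive $(1,1)$-class with positive volume on every subvariety is a K\"ahler class. In dimension three the same holds for all nef classes. In particular, the transcendental Grauert--Riemenschneider conjecture holds for manifolds without subvarieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Nakai--Moishezon criterion detects ample line bundles through their degrees on subvarieties. Demailly and P\u{a}un \cite{DP04} found its transcendental counterpart: on a compact K\"ahler manifold, a nef $(1,1)$-class with positive volume on every subvariety is K\"ahler. Their proof needs a K\"ahler metric to start with. This note addresses the question whether that hypothesis can be dropped, so that the criterion decides whether the manifold is K\"ahler at all.

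Let $X$ be a connected compact complex manifold of dimension $n$, with a Hermitian metric $\omega$, and let $\theta$ be a smooth closed real $(1,1)$-form. The Bott--Chern class $\{\theta\}$ is nef if for every $\e>0$ there is a smooth function $u$ with $\theta+dd^cu\geq-\e\omega$. Our main result is the following.

\begin{theorem}\label{thm: main}
Assume one of the following conditions:
\begin{enumerate}
\item[(a)] there is a bounded $\theta$-psh function on $X$ (for instance, $\theta\geq0$);
\item[(b)] $\{\theta\}$ is nef and $n\leq3$.
\end{enumerate}
If $\int_Y\theta^{\dim Y}>0$ for every irreducible analytic set $Y\subseteq X$ of positive dimension, then $\{\theta\}$ contains a K\"ahler form.
\end{theorem}

A K\"ahler class is nef and satisfies (a) and the numerical condition. The theorem thus characterizes the K\"ahler classes of every compact complex manifold.

The question is a part of the Demailly--P\u{a}un conjecture \cite[Conjecture 0.8]{DP04}, which predicts that a nef class with $\int_X\theta^n>0$ contains a K\"ahler current. For semipositive curvature forms of line bundles this is the Grauert--Riemenschneider conjecture, proved by Siu \cite{Siu84} and Demailly \cite{Dem85}. In that case Theorem \ref{thm: main} follows from Moishezon's work \cite{Moi66}. Surfaces were treated by Buchdahl \cite{Buc99} and Lamari \cite{Lam99}.

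For transcendental classes in dimension $n\geq3$, the results we know of require an additional metric hypothesis. Chiose \cite{Chi16} assumes $dd^c\omega=dd^c\omega^2=0$ (see also \cite{Pop16}). Nguyen \cite{Ngu16} and Li--Wang--Zhou \cite{LWZ24} treat semipositive classes, respectively classes with bounded potentials, in the presence of a pluriclosed metric. Guedj and Lu \cite[Theorem C]{GL22} assume that the Monge--Amp\`ere masses of $\omega$-psh functions are uniformly bounded, and show that this assumption is equivalent to the conclusion of the conjecture. Theorem \ref{thm: main} has no hypothesis of this kind. It has the following consequences.

\begin{theorem}\label{thm: GR}
\begin{enumerate}
\item[(i)] If $\theta\geq0$ and $\{\theta^n=0\}$ contains no positive-dimensional analytic subset of $X$, then $X$ is K\"ahler.
\item[(ii)] Assume that all proper analytic subsets of $X$ are finite. If $\theta\geq0$ and $\theta>0$ at one point, then $X$ is K\"ahler.
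\item[(iii)] A compact complex threefold without curves and surfaces which carries a nef class with $\int_X\theta^3>0$ is a complex torus.
\end{enumerate}
\end{theorem}

We do not prove the full Demailly--P\u{a}un conjecture. Our argument does not cover classes having volume zero on some subvariety, nor nef classes without bounded potentials when $n\geq4$.

The starting point is the method used by Lu \cite{Lu21} to compare Monge--Amp\`ere capacities. In \cite[Lemma 2.2]{Lu21} a singularity is moved from one class to another by taking envelopes of truncated obstacles. The Monge--Amp\`ere measure of each envelope lives on the contact set, where it is controlled by the obstacle, and this prevents the envelopes from tending to $-\infty$. No bound on the masses of other potentials is needed. We apply this on $X\times X$ to get a potential $\Phi$ with a logarithmic pole along the diagonal. The idea of concentrating mass on the diagonal is due to \cite{DP04}. In case (b) we also use a Chern--Levine--Nirenberg inequality which, like \cite[Lemma 3.1]{Lu21}, involves only the difference of two potentials.

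The new step is to use $x\mapsto\Phi(x,\cdot)-\sup\Phi(x,\cdot)$ as a substitute for the Kodaira map. This map takes values in a compact set of functions. By Siu's theorem its fibers, and limits of its fibers, lie in proper analytic sets. Near such sets $\{\theta\}$ is K\"ahler by induction, and distance functions on the target allow us to glue the local potentials into a K\"ahler current.

\subsection*{Organization of the note}
Section \ref{sec: prelim} lists the results that we use. The potential $\Phi$ is constructed in Section \ref{sec: diagonal}. In Section \ref{sec: Kahler} we turn it into a K\"ahler current and prove Theorems \ref{thm: main} and \ref{thm: GR}.

\section{Preliminaries}\label{sec: prelim}
In this section $(X,\omega)$ is a connected compact Hermitian manifold of dimension $n$, and $\beta$ is a smooth real $(1,1)$-form, not necessarily closed. We write $dd^c=\frac i\pi\partial\bar\partial$ and $\beta_u=\beta+dd^cu$. By \cite{Gau77}, $X$ admits a Gauduchon metric, that is, a Hermitian metric with $dd^c\omega^{n-1}=0$. A general reference is \cite{GZ17}.

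\subsection{Quasi plurisubharmonic functions}
We denote by $\PSH(X,\beta)$ the set of quasi-psh functions $u\not\equiv-\infty$ with $\beta_u\geq0$. An $L^1$ function satisfying this inequality agrees almost everywhere with such a function. The set $\{u\in\PSH(X,\beta):\sup_Xu=0\}$ is compact in $L^1(X)$.

Let $\nu(u,x)$ be the Lelong number of $u$ at $x$. By Siu's theorem \cite{Siu74}, $\{x:\nu(u,x)\geq\delta\}$ is a proper analytic subset of $X$ for each $\delta>0$. Lelong numbers are decreasing limits of normalized masses of balls, so they are jointly upper semicontinuous: if $u_j\to u$ in $\PSH(X,\beta)$ for the $L^1$ topology and $x_j\to x$, then
\begin{equation}\label{eq: usc}
\nu(u,x)\geq\limsup_j\nu(u_j,x_j).
\end{equation}

\subsection{Regularization and resolution}
A quasi-psh function \emph{has poles along} an analytic set $A$ if it is smooth outside $A$ and tends to $-\infty$ along $A$. A K\"ahler current is a closed $(1,1)$-current dominating a Hermitian metric. We use the following facts.

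\begin{enumerate}
\item[(R1)] If $u\in\PSH(X,\beta)$ and $\e>0$, there is $v\in\PSH(X,\beta+\e\omega)$ with $v\geq u$ which has poles along a proper, possibly empty, analytic set (\cite{Dem92}, \cite[Theorem 3.2]{DP04}). In particular condition (a) implies that $\{\theta\}$ is nef.
\item[(R2)] Continuous $\omega$-psh functions are uniform limits of smooth functions $u$ with $\omega_u>0$ (\cite{Dem92,BK07}).
\item[(R3)] For each proper analytic set $A$ there is a quasi-psh function with poles along $A$ (\cite[Lemma 2.1]{DP04}).
\item[(R4)] Each irreducible analytic set $Y\subseteq X$ has a resolution $\pi:\tilde Y\to Y$ carrying a quasi-psh function $\psi$ such that $\pi^*\omega+dd^c\psi$ dominates a Hermitian metric on $\tilde Y$. One takes Hironaka's embedded resolution by blow-ups with smooth centers, and $\psi$ with small logarithmic poles along the exceptional divisors (see \cite[Section 3]{DP04}).
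\end{enumerate}

\subsection{Quasi-psh envelopes}
Assume that $\beta_u>0$ for some smooth $u$. For $F\in C^\infty(X)$ we set
\[
P_\beta(F):=\sup\{v\in\PSH(X,\beta):v\leq F\},\qquad D:=\{P_\beta(F)=F\}.
\]
By \cite[Theorem 1.1]{CZ19}, $P_\beta(F)\in C^{1,1}(X)$. Moreover $\beta_F\geq0$ on $D$ and
\begin{equation}\label{eq: contact}
(\beta+dd^cP_\beta(F))^n={\bf 1}_D\,\beta_F^n,
\end{equation}
see \cite[Section 2.1]{GL22}.

\subsection{Regularized maxima}
We need a standard computation for functions which are merely integrable.

\begin{lemma}\label{lem: max}
Let $\eta\geq0$ be a smooth $(1,1)$-form. Let $a,b$ be locally integrable functions on an open set, with $\beta_a\geq0$ and $\beta_b\geq\eta$. If $\kappa:\mathbb R\to\mathbb R$ is smooth and convex with $0\leq\kappa'\leq1$, then
\[
\beta+dd^c\big(a+\kappa(b-a)\big)\geq\kappa'(b-a)\,\eta.
\]
\end{lemma}

\begin{proof}
For smooth $a,b$ the left-hand side equals
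\begin{equation}\label{eq: max}
(1-\kappa')\beta_a+\kappa'\beta_b+\kappa''\,d(b-a)\wedge d^c(b-a),
\end{equation}
and the inequality follows. In general we convolve $a,b,\beta,\eta$ in a chart and pass to the limit. This is possible because $\kappa$ is Lipschitz and $\kappa'$ is bounded and continuous.
\end{proof}

\section{Potentials with poles along the diagonal}\label{sec: diagonal}
In this section $\theta$ is closed, satisfies (a) or (b), and
\[
V:=\int_X\theta^n>0.
\]
Nothing is assumed about proper subvarieties. We take $\omega$ Gauduchon. On $M:=X\times X$, the subscripts $1,2$ on a form denote its pull-backs by the two projections. We set
\[
\Theta:=\theta_1+\theta_2,\qquad\gamma:=\omega_1+\omega_2,\qquad(u\oplus u)(x,y):=u(x)+u(y).
\]
Since $\{\theta\}$ is nef, \eqref{eq: contact} applies to $\theta+\e\omega$ and to $\Theta+\e\gamma$ for every $\e>0$.

We begin with a Chern--Levine--Nirenberg inequality. As in \cite[Lemma 3.1]{Lu21}, its constant does not depend on the size of the reference potential.

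\begin{lemma}\label{lem: CLN}
Assume that $n=3$, and fix $B,K>0$. Let $\e\in(0,1)$, and let $u$ be a smooth function such that $\alpha:=\theta+\e\omega+dd^cu>0$ and $\int_X\alpha^3\leq B$. Set $\Omega:=\alpha_1+\alpha_2$. Then every continuous $\varphi\in\PSH(M,\Omega)$ with $|\varphi|<K$ satisfies
\[
\int_M\Omega_\varphi^6\geq20V^2-C\e,
\]
where $C$ depends only on $X,\omega,\theta,B,K$.
\end{lemma}

\begin{proof}
By (R2) and Bedford--Taylor's convergence theorem \cite{BT82}, it suffices to consider the set $\mathcal F$ of smooth $\Omega$-psh functions with $|\varphi|<K$.

{\bf Step 1.} Set $a_k:=\int_X\alpha^{3-k}\wedge\omega^k$. The numbers $a_0$ and $a_3$ are bounded, and so is $a_2$ because $dd^c\omega^2=0$. Stokes' theorem gives
\[
V=\int_X(\alpha-\e\omega)^3=a_0-3\e a_1+3\e^2a_2-\e^3a_3.
\]
Hence
\begin{equation}\label{eq: ak}
a_0\geq V-C\e^2,\qquad a_1\leq C/\e.
\end{equation}

{\bf Step 2.} Set $m_k:=\sup_{\varphi\in\mathcal F}\int_M\Omega_\varphi^{6-k}\wedge\gamma^k$ for $k\leq6$, and $m_k:=0$ for $k>6$. We claim that
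\begin{equation}\label{eq: mk}
m_k\leq C/\e\quad\text{for }k\geq3.
\end{equation}
Let $\tau$ be a fixed smooth real $(k,k)$-form with $k\leq5$, and let $p=6-k$. For $\varphi\in\mathcal F$, integration by parts gives
\begin{equation}\label{eq: ibp}
\int_M(\Omega_\varphi^p-\Omega^p)\wedge\tau=p\int_0^1\int_M\varphi\,dd^c\big(\Omega_{s\varphi}^{p-1}\wedge\tau\big)\,ds.
\end{equation}
Note that $s\varphi\in\mathcal F$. Since $\Omega_{s\varphi}-\e\gamma$ is a closed $(1,1)$-form, we have
\begin{equation}\label{eq: torsion}
dd^c\big(\Omega_{s\varphi}^{p-1}\wedge\tau\big)=\Omega_{s\varphi}^{p-1}\wedge dd^c\tau+\e\,\Omega_{s\varphi}^{p-2}\wedge\tau'+\e^2\,\Omega_{s\varphi}^{p-3}\wedge\tau''.
\end{equation}
Here $\tau',\tau''$ depend only on $\tau$ and $\gamma$, and terms with negative exponents are omitted. A fixed real $(j,j)$-form $\sigma$ satisfies $|\Omega_{s\varphi}^{6-j}\wedge\sigma|\leq C\,\Omega_{s\varphi}^{6-j}\wedge\gamma^j$. Taking $\tau=\gamma^k$ we thus get
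\[
m_k\leq\int_M\Omega^{6-k}\wedge\gamma^k+C(m_{k+1}+m_{k+2}+m_{k+3}).
\]
The integral is a linear combination of the products $a_ia_j$ with $i+j=k$. If $k\geq3$, at most one of $i,j$ equals $1$, so the integral is at most $C/\e$. The claim follows by descending induction from $m_6=\int_M\gamma^6$.

{\bf Step 3.} We next take $\tau=\omega_i^2$, $i=1,2$. Since $dd^c\tau=0$, it follows from \eqref{eq: mk}, \eqref{eq: ibp} and \eqref{eq: torsion} that
\begin{equation}\label{eq: m2}
\int_M\Omega_\varphi^4\wedge\omega_i^2\leq4a_0a_2+C(\e m_4+\e^2m_5)\leq C,\qquad\varphi\in\mathcal F.
\end{equation}
Finally we take $\tau=1$, for which
\[
dd^c\Omega_{s\varphi}^5=5\e\,(dd^c\omega_1+dd^c\omega_2)\wedge\Omega_{s\varphi}^4+20\e^2\,d\gamma\wedge d^c\gamma\wedge\Omega_{s\varphi}^3.
\]
For $C$ large the forms $C\omega^2\pm dd^c\omega$ are strongly positive on $X$, hence so are their pull-backs to $M$. Therefore \eqref{eq: mk}, \eqref{eq: ibp} and \eqref{eq: m2} yield
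\[
\Big|\int_M\Omega_\varphi^6-\int_M\Omega^6\Big|\leq C(\e+\e^2m_3)\leq C\e.
\]
Since $\int_M\Omega^6=20a_0^2$, we conclude by \eqref{eq: ak}.
\end{proof}

\begin{lemma}\label{lem: mass}
For every $F\in C^\infty(M)$ we have
\[
\liminf_{\e\to0^+}\int_M\big(\Theta+\e\gamma+dd^cP_{\Theta+\e\gamma}(F)\big)^{2n}\geq\binom{2n}{n}V^2.
\]
\end{lemma}

\begin{proof}
Assume (a), and let $\phi$ be a bounded $\theta$-psh function. Then $\phi\oplus\phi-C\leq P_{\Theta+\e\gamma}(F)\leq F$ with $C$ independent of $\e$. As $\e\searrow0$ the envelopes therefore decrease to a bounded $\Theta$-psh function $w$. By \cite{BT82} their masses converge to $\int_M\Theta_w^{2n}$. Since $\Theta$ is closed, this equals $\int_M\Theta^{2n}=\binom{2n}nV^2$.

Assume now that $\{\theta\}$ is nef and $n=3$. Set $v_\e:=P_{\theta+\e\omega}(0)$. By \eqref{eq: contact} its Monge--Amp\`ere mass is bounded independently of $\e\in(0,1)$. By (R2) we can thus find a smooth $u_\e$ with $|u_\e-v_\e|<1$ which satisfies the assumptions of Lemma \ref{lem: CLN}, with $B$ independent of $\e$.

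We have $P_{\Theta+\e\gamma}(0)=v_\e\oplus v_\e$. Indeed, the right-hand side is a candidate. If $w$ is any candidate, then $w(\cdot,y)\leq v_\e$ for all $y$. Hence $w(x,\cdot)-v_\e(x)\leq0$, and so $w(x,\cdot)-v_\e(x)\leq v_\e$, for all $x$. It follows that
\[
\varphi:=P_{\Theta+\e\gamma}(F)-u_\e\oplus u_\e
\]
satisfies $|\varphi|<\sup|F|+2$, and Lemma \ref{lem: CLN} gives the result.

If $n\leq2$, we apply the three-dimensional case to $X\times\mathbb P^{3-n}$, with the form $\theta+\omega_{FS}$, the Gauduchon metric $\omega+\omega_{FS}$, and the pull-back of $F$. Restricting to slices shows that the envelope is the pull-back of $P_{\Theta+\e\gamma}(F)$. The inequality then follows from Fubini's theorem.
\end{proof}

We call $\Phi\in\PSH(X\times X,\theta_1+\theta_2)$ a \emph{kernel for $\theta$} if there is $\delta>0$ such that
\begin{equation}\label{eq: kernel}
\nu(\Phi(x,\cdot),x)\geq\delta\quad\text{whenever }\Phi(x,\cdot)\not\equiv-\infty.
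\end{equation}

\begin{theorem}\label{thm: kernel}
If $\theta$ satisfies (a) or (b) and $\int_X\theta^n>0$, then $\theta$ admits a kernel.
\end{theorem}

Potentials with poles at finitely many fixed points were constructed in \cite{TW12,Ngu16,LWZ24}. What matters here is that they depend plurisubharmonically on the pole. The proof follows the idea of \cite[Lemma 2.2]{Lu21}.

\begin{proof}
Let $N=2n$, let $\Delta\subset M$ be the diagonal, and let $\hat M$ be the blow-up of $M$ along $\Delta$, with exceptional divisor $E$. We identify $M\setminus\Delta$ with $\hat M\setminus E$. Cover $X$ by finitely many charts $(U_j,z^j)$, $j\geq1$. Take a partition of unity $(\chi_0,\chi_1,\dots)$ on $M$ subordinate to the cover by $M\setminus\Delta$ and the sets $U_j\times U_j$, and set
\[
q(x,y):=\chi_0(x,y)+\sum_{j\geq1}\chi_j(x,y)\,|z^j(x)-z^j(y)|^2.
\]
On $\hat M$ the function $q$ is the squared norm of the canonical section of $\mathcal O(E)$ for a smooth metric. Hence $dd^c\log q$ extends from $\hat M\setminus E$ to a smooth form $\xi$ on $\hat M$. Fix a Gauduchon metric $\hat\gamma$ on $\hat M$ so large that $\Theta+\gamma\leq\hat\gamma/2$ and $\pm\xi\leq\hat\gamma/2$. Set $v:=\int_{\hat M}\hat\gamma^N$.

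The functions $F_k:=\log(q+e^{-k})$ are smooth on $M$, and
\[
dd^cF_k=\frac q{q+e^{-k}}\,\xi+R_k,\qquad R_k:=\frac{qe^{-k}}{(q+e^{-k})^2}\,d\log q\wedge d^c\log q.
\]
The first identity shows that $R_k$ is smooth on $\hat M$. We have $R_k\geq0$ and $R_k^2=0$. Since $\int_{\hat M}dd^cF_k\wedge\hat\gamma^{N-1}=0$, we also have $\int_{\hat M}R_k\wedge\hat\gamma^{N-1}\leq v$.

Fix $\delta\in(0,1)$ and $L>0$ such that
\[
N\delta v\leq V^2/2,\qquad\int_{\{q<e^{-L}\}}\hat\gamma^N<V^2/2.
\]
By Lemma \ref{lem: mass}, for each $k\geq1$ there is $\e_k\in(0,1/k)$ such that $\Phi_k:=P_{\Theta+\e_k\gamma}(\delta F_k)$ has Monge--Amp\`ere mass at least $V^2$. On the contact set $D_k=\{\Phi_k=\delta F_k\}$, away from $\Delta$, we have
\[
0\leq\Theta+\e_k\gamma+\delta\,dd^cF_k\leq\hat\gamma+\delta R_k.
\]
As $\Delta$ has measure zero, \eqref{eq: contact} gives
\[
V^2\leq\int_{D_k\setminus\Delta}\big(\hat\gamma^N+N\delta R_k\wedge\hat\gamma^{N-1}\big)\leq\int_{D_k\setminus\Delta}\hat\gamma^N+V^2/2.
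\]
Thus $D_k$ meets $\{q\geq e^{-L}\}$, and $-\delta L\leq\sup_M\Phi_k\leq\delta\sup_MF_1$. A subsequence of $(\Phi_k)$ therefore converges in $L^1$ to some $\Phi\in\PSH(M,\Theta)$. Since $\Phi_k\leq\delta F_j$ for $k\geq j$, we have $\Phi\leq\delta F_j$ for all $j$. Hence $\Phi\leq\delta\log q$, which implies \eqref{eq: kernel}.
\end{proof}

\section{Construction of K\"ahler metrics}\label{sec: Kahler}
The key lemma says that, once a kernel exists, strict positivity only has to be checked near proper analytic subsets. We allow a degenerate form $\eta$ because the lemma will be applied on resolutions.

\begin{lemma}\label{lem: key}
Let $X$ be a connected compact complex manifold, $\theta$ a smooth closed real $(1,1)$-form admitting a kernel, and $\eta\geq0$ a smooth $(1,1)$-form. Assume that:
\begin{enumerate}
\item[(1)] for every $\e>0$ there is $u\in C^\infty(X)$ with $\theta_u\geq-\e\eta$;
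\item[(2)] for every proper analytic set $Y\subset X$ there are $h\in C^\infty(X)$ and $c>0$ with $\theta_h\geq c\eta$ in a neighborhood of $Y$.
\end{enumerate}
Then $\theta_\varphi\geq c'\eta$ on $X$ for some $\varphi\in\PSH(X,\theta)$ and some $c'>0$.
\end{lemma}

\begin{proof}
Let $\Phi$ be a kernel, with constant $\delta$, and set $\rho(x):=\sup_{y\in X}\Phi(x,y)$. As $X$ is compact, $\rho$ is upper semicontinuous, hence $\rho\in\PSH(X,\theta)$. The set $X^0:=\{\rho>-\infty\}$ has full measure. For $x\in X^0$ the function
\[
g_x:=\Phi(x,\cdot)-\rho(x)
\]
belongs to the compact set $\mathcal K:=\{g\in\PSH(X,\theta):\sup_Xg=0\}$, and $\nu(g_x,x)\geq\delta$.

Fix a smooth volume form $dV$ of total mass $1$. The map $g\mapsto e^g$ from $\mathcal K$ to $L^2(dV)$ is continuous and injective, so it is a homeomorphism onto its image. For $g\in\mathcal K$ and $x\in X^0$ we define
\[
W_g(x):=\int_X\big(e^{g_x(y)}-e^{g(y)}\big)^2dV(y),\qquad\Psi(x):=5\rho(x)+2\int_Xe^{g_x(y)}dV(y).
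\]

{\bf Step 1.} We claim that, for every $g\in\mathcal K$,
\begin{equation}\label{eq: W}
5\theta+dd^c\Psi\geq0,\qquad5\theta+dd^c(\Psi+W_g)\geq0.
\end{equation}
For $\lambda\in[0,1]$ consider
\[
\chi_\lambda(s):=(e^s-\lambda)^2+2e^s=e^{2s}+2(1-\lambda)e^s+\lambda^2,\qquad s\leq0.
\]
This function is convex with $0\leq\chi_\lambda'\leq4$. Cutting off its second derivative for $s>0$, we extend it to a smooth convex function on $\mathbb R$ with derivative in $[0,5]$. For almost every $y$ the function $\Phi(\cdot,y)$ is $\theta$-psh, and it lies below $\rho$. Lemma \ref{lem: max}, with $\kappa=\chi_\lambda/5$, gives
\[
5\theta+dd^c\big(5\rho+\chi_\lambda(\Phi(\cdot,y)-\rho)\big)\geq0.
\]
We take $\lambda=e^{g(y)}$ and integrate in $y$. Fubini's theorem applies because the $\chi_\lambda$ are uniformly bounded on $(-\infty,0]$. This proves the second inequality in \eqref{eq: W}. The same argument with $2e^s$ in place of $\chi_\lambda(s)$ proves the first one.

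{\bf Step 2.} We locate the small sublevel sets of $W_g$. By Siu's theorem,
\[
Y_g:=\{y\in X:\nu(g,y)\geq\delta\}
\]
is a proper analytic set. By (2) there are open sets $Y_g\subset U_g'\Subset U_g$, a function $h_g\in C^\infty(X)$ and $c_g>0$ such that $\theta+dd^ch_g\geq c_g\eta$ on $U_g$. These sets may be empty.

We claim that for some $r_g>0$,
\begin{equation}\label{eq: well}
W_g\geq3r_g\quad\text{on }X^0\setminus U_g'.
\end{equation}
Otherwise there are points $x_j\in X^0\setminus U_g'$ with $W_g(x_j)\to0$, which means that $g_{x_j}\to g$ in $L^1$. After extraction $x_j\to x\notin U_g'$. But \eqref{eq: usc} gives $\nu(g,x)\geq\delta$, so $x\in Y_g\subset U'_g$. This contradiction proves the claim.

By compactness, $\mathcal K$ is covered by finitely many of the open sets
\[
\Big\{g'\in\mathcal K:\int_X(e^{g'}-e^g)^2dV<r_g\Big\}.
\]
We denote the corresponding data by $W_i,r_i,U_i,U_i',h_i,c_i$, for $i=1,\dots,m$. Then
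\begin{equation}\label{eq: cover}
X^0=\bigcup_{i=1}^m\{W_i<r_i\}.
\end{equation}

{\bf Step 3.} We now glue. Set $c:=\min_ic_i$ and $\e:=c/(2m)$. Take $u$ as in (1), and then $t>0$ so small that $t|h_i-u|\leq r_i/2$ on $X$ for all $i$. Set
\[
\beta:=(5+t)\theta+t\e\eta,\qquad a_i:=\Psi+W_i+tu,\qquad b_i:=\Psi+2r_i+th_i.
\]
By \eqref{eq: W} we have $\beta+dd^ca_i\geq0$ on $X$, and $\beta+dd^cb_i\geq tc\eta$ on $U_i$. The unbounded function $\Psi$ cancels in the difference:
\[
b_i-a_i=2r_i-W_i+t(h_i-u).
\]
This difference is negative on $X^0\setminus U_i'$ by \eqref{eq: well}, and it exceeds $r_i/2$ on $\{W_i<r_i\}$.

Choose a smooth convex function $\kappa_i$ with $\kappa_i=0$ on $(-\infty,0]$ and $\kappa_i'=1$ on $[r_i/2,+\infty)$. Set $\varphi_i:=a_i+\kappa_i(b_i-a_i)\in L^1(X)$. Then
\[
\beta+dd^c\varphi_i\geq tc\,{\bf 1}_{\{W_i<r_i\}}\,\eta\quad\text{on }X.
\]
Indeed, on $U_i$ this follows from Lemma \ref{lem: max}. On $X\setminus\overline{U_i'}$ we have $\varphi_i=a_i$ almost everywhere and the right-hand side vanishes. Summing over $i$ and using \eqref{eq: cover}, we arrive at
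\[
m(5+t)\theta+dd^c\sum_{i=1}^m\varphi_i\geq t(c-m\e)\eta=\frac{tc}2\,\eta.
\]
Dividing by $m(5+t)$ finishes the proof.
\end{proof}

We say that $\{\theta\}$ is \emph{K\"ahler along} an analytic set $Y\subseteq X$ if there is $h\in C^\infty(X)$ such that $\theta_h$ is positive definite on $T_xX$ for all $x\in Y$. The next lemma is the gluing argument of P\u{a}un \cite{Pau98} and \cite[Proposition 3.3]{DP04}. We include its proof to make clear that no K\"ahler metric is involved.

\begin{lemma}\label{lem: glue}
Let $d\geq1$. Assume that $\{\theta\}$ is K\"ahler along all analytic sets of dimension less than $d$. Assume also that every irreducible analytic set of dimension $d$ has a resolution on which the pull-back of $\{\theta\}$ contains a K\"ahler current. Then $\{\theta\}$ is K\"ahler along all analytic sets of dimension $d$.
\end{lemma}

\begin{proof}
Let $\dim Y=d$, and let $\pi:\tilde Y\to Y$ be the disjoint union of the given resolutions of its $d$-dimensional components. By (R1) there is a K\"ahler current $\pi^*\theta+dd^c\varphi$ on $\tilde Y$ such that $\varphi$ has poles along a nowhere dense analytic set $A$.

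Choose an analytic set $Z\subset Y$ of dimension less than $d$ which contains $\pi(A)$, the singular locus of $Y$ and its lower-dimensional components, and such that $\pi$ is an isomorphism over $Y\setminus Z$. Add to $\varphi$ a small multiple of a function with poles along $\pi^{-1}(Z)$, given by (R3). We can then view $\varphi$ as a smooth function on the manifold $Y\setminus Z$ which satisfies $\theta_\varphi>0$ there and tends to $-\infty$ along $Z$.

By assumption there is $h_0\in C^\infty(X)$ with $\theta+dd^ch_0>0$ on an open set $U\supset Z$. Subtracting a constant from $h_0$, we can assume that $\varphi-h_0>1$ on the compact set $Y\setminus U$. Let $\kappa$ be smooth and convex, with $\kappa=0$ on $(-\infty,0]$ and $\kappa'=1$ on $[1,+\infty)$. The function $f:=\kappa(\varphi-h_0)$ has compact support in $Y\setminus Z$. We extend it to a smooth function on $X$ which vanishes near $Z$. The form
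\[
\sigma:=\theta+dd^c(h_0+f)
\]
is positive definite on $T_xX$ for $x\in Z$. By \eqref{eq: max} it is positive definite on $T_xY$ for $x\in Y\setminus Z$.

Let $Q:=\sum_j\chi_j\sum_k|f_{jk}|^2$, where $(\chi_j)$ is a partition of unity and the $f_{jk}$ generate the ideal sheaf of $Y$ near the support of $\chi_j$. At each $x\in Y$ the form $dd^cQ$ is semipositive, and its kernel is $T_xY$ if $x\notin Z$. Thus $\sigma$ is positive definite on this kernel at every point of $Y$. By compactness of the unit sphere bundle of $TX|_Y$, the form $\sigma+C\,dd^cQ$ is positive definite along $Y$ for $C$ large.
\end{proof}

\subsection*{Proof of Theorem \ref{thm: main}}
In both cases $\{\theta\}$ is nef, by (R1). We show by induction on $d$ that $\{\theta\}$ is K\"ahler along every analytic set of dimension at most $d$. The case $d=0$ is clear, and the case $d=n$ is the theorem.

Let $Y\subseteq X$ be irreducible of dimension $d\geq1$, and let $\pi:\tilde Y\to Y$ and $\psi$ be as in (R4). The form $\pi^*\theta$ satisfies (a) or (b) on the connected manifold $\tilde Y$, and
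\[
\int_{\tilde Y}(\pi^*\theta)^d=\int_Y\theta^d>0.
\]
By Theorem \ref{thm: kernel} it admits a kernel.

We apply Lemma \ref{lem: key} on $\tilde Y$ with $\eta:=\pi^*\omega$. Condition (1) is obtained by pulling back the potentials given by the nefness of $\{\theta\}$. If $A\subset\tilde Y$ is a proper analytic set, then $\pi(A)$ is analytic of dimension less than $d$. By induction there are $h\in C^\infty(X)$ and $c>0$ with $\theta_h\geq c\omega$ near $\pi(A)$, and pulling back gives condition (2).

We thus obtain $\varphi$ and $c'>0$ with $\pi^*\theta+dd^c\varphi\geq c'\pi^*\omega$. Hence
\[
\pi^*\theta+dd^c(\varphi+c'\psi)\geq c'(\pi^*\omega+dd^c\psi),
\]
and the left-hand side is a K\"ahler current on $\tilde Y$. Lemma \ref{lem: glue} completes the induction. \qed

\subsection*{Proof of Theorem \ref{thm: GR}}
In case (i), every irreducible analytic set $Y$ of positive dimension meets the open set where $\theta>0$. Hence $\int_Y\theta^{\dim Y}>0$, and Theorem \ref{thm: main}(a) applies. Statement (ii) is a special case of (i). In case (iii), Theorem \ref{thm: main}(b) shows that $X$ is K\"ahler. By a theorem of Campana, Demailly and Verbitsky \cite{CDV14}, a compact K\"ahler threefold without curves and surfaces is a complex torus. \qed

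\end{document}
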